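\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[prop]{Remark}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\cP{{\mathcal P}}
\def\inter{\mathop{\rm int}\nolimits}
\def\co{\colon\thinspace}

\begin{document}
\title{Stein structures on the interiors of topological 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the Andreotti--Frankel theorem in real dimension 4. Suppose that a compact, oriented topological 4-manifold is simple homotopy equivalent to a finite 2-complex, and that its fundamental group is subexponentially amenable (for example, finite or solvable). Then its interior is homeomorphic to a Stein surface, and every embedding of the interior in a complex surface is topologically isotopic to one with Stein image. The boundary is arbitrary and the manifold need not be smoothable. For cyclic fundamental groups, this determines exactly which interiors are homeomorphic to Stein surfaces. In particular, the interior of every compact, contractible 4-manifold is homeomorphic to a domain of holomorphy in $\C^2$. The proof confines the difficulty to a part of the boundary that carries almost none of its fundamental group, where Freedman theory applies.
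\end{abstract}
\maketitle

\section{Introduction}

A Stein manifold of complex dimension $n$ has an exhausting Morse function with indices at most $n$, and hence the homotopy type of an $n$-complex \cite{AF}. For $n\ne2$, Eliashberg \cite{E} proved that such a function and an almost-complex structure suffice for the existence of a Stein structure. Gompf proved the corresponding statements for $n=2$ in the topological category. A {\em 2-handlebody} is a 4-dimensional handlebody with all indices at most 2. An oriented topological 4-manifold is homeomorphic to a Stein surface if and only if it is the interior of a possibly infinite 2-handlebody \cite[Theorem~3.1]{Ann}. The same condition characterizes the open subsets of a complex surface that are topologically isotopic to Stein open subsets \cite[Corollary~1.2]{steintop}.

What remains is to recognize the manifolds that can be built without 3-handles. In higher dimensions, handle trading reduces the analogous problem to homotopy theory \cite{W}. In dimension 4 this fails smoothly, since some exotic smoothings of $\R^4$ require infinitely many 3-handles \cite{T}. Gompf conjectured that it also fails topologically, already for the contractible manifold $\Delta$ bounded by the Poincar\'e sphere \cite[Conjecture~4.14]{TPC}. We show that a homotopy-theoretic condition does suffice, in great generality.

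The {\em subexponentially amenable} groups form the smallest class that contains the groups of subexponential growth and is closed under subgroups, quotients, extensions and directed unions. They include all finite and all solvable groups, and they are {\em good} in the sense of Freedman theory \cite{FT}, \cite{KQ}.

\begin{thm}\label{main}
Let $Y$ be a compact, connected, oriented topological 4-manifold that is simple homotopy equivalent to a finite 2-complex, with $\pi_1(Y)$ subexponentially amenable. Then $\inter Y$ is homeomorphic to the interior of a possibly infinite 2-handlebody. Consequently, it is homeomorphic to a Stein surface, and every open subset of a complex surface that is homeomorphic to $\inter Y$ is topologically isotopic to a Stein open subset.
\end{thm}

\noindent For the smallest groups we obtain a complete characterization.

\begin{cor}\label{cyclic}
For a compact, connected, oriented topological 4-manifold $Y$ with cyclic fundamental group, the following are equivalent:
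\begin{itemize}
\item[a)] $\inter Y$ is homeomorphic to a Stein surface.
\item[b)] $Y$ has the homotopy type of a 2-complex.
\item[c)] $\partial Y$ is nonempty and connected, and $\pi_1(\partial Y)\to\pi_1(Y)$ is onto.
\end{itemize}
\end{cor}

\noindent Thus, a simply connected $Y$ has Stein interior up to homeomorphism exactly when it has one boundary component.

\begin{cor}\label{examples}
\begin{itemize}
\item[a)] The interior of every compact, contractible topological 4-manifold is homeomorphic to a bounded domain of holomorphy in $\C^2$. Hence, for every homology 3-sphere $M$, some contractible domain of holomorphy has its end homeomorphic to $\R\times M$.
\item[b)] If $M$ is 0-surgery on a knot with Alexander polynomial 1, some domain of holomorphy in $\C^2$ with the homotopy type of a circle has its end homeomorphic to $\R\times M$.
\item[c)] Let $F$ be a closed, connected, locally flat real surface in a closed, simply connected complex surface $X$. If $\pi_1(X-F)$ is abelian, then $X-F$ is topologically isotopic to a Stein open subset.
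\end{itemize}
\end{cor}

\noindent The case $Y=\Delta$ disproves the conjecture above.

The essential feature of Theorem~\ref{main} is that nothing is assumed about $\partial Y$. The standard tools for recognizing an open 4-manifold, the end theorem and the proper s-cobordism theorem \cite{FQ}, require the fundamental group at infinity to be good. Here that group is $\pi_1(\partial Y)$, which usually contains a nonabelian free group. It does so for every hyperbolic boundary, and for every homology sphere other than $S^3$ and the Poincar\'e sphere. Such groups have long been expected not to be good, and a proof of this has been announced \cite{OAI}. We make no use of that announcement, but it indicates that the difficulty has to be circumvented.

We do this by arranging the whole infinite construction to take place over a 3-dimensional handlebody in $\partial Y$ whose fundamental group has cyclic image in $\pi_1(\partial Y)$. This is the content of Theorem~\ref{model}, from which we derive Theorem~\ref{main} in Section~\ref{Stein}. In Section~\ref{Kernels}, we reduce Theorem~\ref{model} to finding nested subhandlebodies that carry a given summand of an intersection form, each with small fundamental group in the next. That completes the proof for cyclic groups. The general case requires Section~\ref{Null}, where we prove analogues of the $\pi_1$-null disk lemma \cite{FT} and of Freedman's reimbedding theorem \cite{F} that never create 3-handles in the complement.

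Several ingredients adapt known ideas. Killing perfect subgroups by finger moves is due to Casson \cite{C}, and handle slides that control both sides of a decomposition appear in \cite{CFHS}. Disk embedding under a hypothesis on the image of a fundamental group is used by Cha and Powell \cite{CP}. The link calculus of Section~\ref{Null} is modeled on claspers \cite{H} and split Whitney towers \cite{ST}. Its counting argument descends from Krushkal and Quinn \cite{KQ}; see also \cite{K}.

We use the following conventions. Manifolds are oriented, and a bar reverses orientation. From now on, 2-handlebodies are compact and connected unless otherwise stated. We write $X'\le X$ if $X$ is obtained from $X'$ by attaching 1- and 2-handles (and collars), and then $X-X'$ denotes the closure of the complement. The {\em image} of an inclusion means the image of its map on fundamental groups. Homotopies of links allow arbitrary crossings. Spheres in a 4-manifold $V$ are based, and their intersection matrix has entries in $\Z[\pi_1(V)]$. It is {\em integral} if all entries lie in $\Z$, and {\em hyperbolic} if it is a sum of blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Since $V$ is oriented, this matrix determines the reduced self-intersection numbers.

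\section{Constructing Stein interiors}\label{Stein}

In this section we prove Theorem~\ref{main}, assuming one result whose proof occupies the rest of the paper.

\subsection{Finger moves}

Let $L$ be a framed link in the interior of a compact, connected 3-manifold $S$. Let $S[L]$ be $I\times S$ with 2-handles attached along $\{0\}\times L$. This is a cobordism rel boundary from the surgered manifold $S_L$ up to $S$. It is also built from $S_L$ by attaching 2-handles along the dual link $L^*$, and then $L$ is the link of belt circles.

\begin{lem}\label{finger}
Suppose $L$ normally generates a perfect subgroup of $\pi_1(S)$. Then there are a framed link $L'$ homotopic to $L$ and a decomposition $S[L]=W\cup S[L']$, a product near $\partial S$, such that:
\begin{itemize}
\item[a)] $W$ is built from $S_L$ by attaching 1-handles, and then 2-handles along a link homotopic to $L^*$.
\item[b)] There is a map $\iota\co S[L]\to W$, fixing $S_L$, whose composite with inclusion is homotopic to the identity rel $S_L$. It extends to a homotopy equivalence $S[L]\vee\bigvee S^1\to W$ sending the circles to the components of $(L')^*$, up to free homotopy.
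\end{itemize}
\end{lem}

\begin{proof}
The meridians of $L^*$ in $S_L-L^*=S-L$ are homotopic in $S$ to the components of $L$. By perfectness, the $j$th component of $L$ is a word $w_j$ in finitely many conjugates of these meridians, with every exponent sum zero. Realize the conjugates by arcs from a point to $L^*$, and thicken these to a 3-ball $D_j\subset S_L$ meeting $L^*$ in one strand for each conjugate. We can take the balls to be disjoint. Represent $w_j$ by a knot in $D_j-L^*$, and change crossings until it is unknotted in $D_j$. These knots, 0-framed, form $L'$.

View $S[L]$ as $I\times S_L$ with handles on $\{1\}\times L^*$. Push spanning disks for $L'$ into the 4-balls $I\times D_j$. A neighborhood of the union of $S$ with these disks is a copy of $S[L']$. Let $W$ be its complement. Removing each disk from $I\times S_L$ adds a 1-handle. Each strand of $L^*$ has linking number zero with the unknot in its ball, so it can be homotoped to $\partial D_j$ in the complement of that unknot. Thus the attaching link is homotopic to $\{0\}\times L^*$ in the complement of the disks, by a homotopy that is vertical outside the balls $I\times D_j$. Both conclusions follow.
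\end{proof}

\subsection{Freedman theory with good image}

We need two standard theorems in a form that follows from their published proofs.

\begin{thm}\label{local}
Let $U\subset V$ be compact, connected topological 4-manifolds, with the frontier of $U$ bicollared. Suppose that the image of $\pi_1(U)\to\pi_1(V)$ is good.
\begin{itemize}
\item[a)] If $2k$ classes in $\pi_2(U)$ have hyperbolic intersection matrix over $\Z[\pi_1(U)]$, then there is a homeomorphism $V\approx V'\#k(S^2\times S^2)$ under which they are represented by the standard spheres.
\item[b)] If $U'$ is s-cobordant to $U$ rel boundary, then $(V-U)\cup U'$ is homeomorphic to $V$ rel boundary.
\end{itemize}
\end{thm}

\begin{proof}
For $U=V$, these are the hyperbolic embedding theorem \cite[Section~2.1]{PRT} and the s-cobordism theorem \cite[Theorem~7.1A]{FQ}; see also \cite[Chapter~20]{DET}. Each is reduced, with no hypothesis on fundamental groups, to the disk embedding theorem for some Whitney disks in the complement of a $\pi_1$-negligible family of spheres. In (b) these lie in a middle level of the cobordism. The proof of the disk embedding theorem then builds capped gropes and dual capped tori, again with no such hypothesis. Carry out all of these steps in $U$, or in the middle level of the given s-cobordism. Then enlarge the ambient manifold by gluing in $V-U$. The complement of the spheres now has fundamental group $\pi_1(V)$.

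Goodness enters the proof only at the next step \cite[Section~1.2]{PRT}. There the capped gropes are replaced, within their own neighborhood, by ones whose double point loops are nullhomotopic in the ambient manifold. By the definition of a good group, this requires only that the fundamental groups of the capped gropes map into a good subgroup of the ambient group (compare \cite[Theorem~3.4]{CP}). In our case they map into the image of $\pi_1(U)$. The rest of the proof applies unchanged in the enlarged manifold.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We write $M=\partial Y$ and $\Gamma=\pi_1(Y)$. The following theorem is proved in Sections~\ref{Kernels} and~\ref{Null}.

\begin{thm}\label{model}
For $Y$ as in Theorem~\ref{main}, there is a homeomorphism
$$Y\#Z_0\approx X\cup M_r[L]\cup M[r].$$
Here $Z_0$ is a closed, simply connected, spin topological 4-manifold and $X$ is a 2-handlebody. There are 3-dimensional handlebodies $G_0\subset G_1\subset G_2\subset M$ with $r\subset G_0$ and $L\subset(G_0)_r$, such that:
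\begin{itemize}
\item[a)] Each of the three inclusions $G_0\subset G_1\subset G_2\subset M$ has cyclic image.
\item[b)] The link $r$ is nullhomotopic in $G_0$. The resulting spheres in $G_0[r]$ have integral intersection matrix, and represent a basis of $H_2(Z_0)\subset\pi_2(Y\#Z_0)$.
\item[c)] The link $L$ is homotopic to $r^*$ in $(G_0)_r$.
\end{itemize}
\end{thm}

\noindent A cobordism constructed over $G_j$ is a product along $\partial G_j$, so it extends by a product over any larger submanifold of $M$. We keep the same symbol for the extension, and specify the 3-manifold over which we are working.

\begin{proof}[Proof of Theorem~\ref{main}]
{\em Step 1: Removing $Z_0$.} The form on $H_2(Z_0\#\overline{Z_0})$ is even with signature zero, so it has a hyperbolic basis. By \cite{F}, this is the standard basis for some homeomorphism with $\#k(S^2\times S^2)$. By (b), the basis is represented in $G_0[r]\#\overline{Z_0}$ with hyperbolic intersection matrix. Theorem~\ref{local}(a) gives a splitting
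$$G_1[r]\#\overline{Z_0}\approx H\#k(S^2\times S^2)$$
in which it is again standard. The inclusion $G_1\to H$ is an isomorphism on $\pi_1$ and on homology with group ring coefficients, so it is a homotopy equivalence. By duality, $H_*(H,(G_1)_r)$ also vanishes with group ring coefficients.

Let $Y'=X\cup M_r[L]\cup H$, where $H$ is taken over $M$. Then $Y'\#k(S^2\times S^2)\approx Y\#k(S^2\times S^2)$, preserving the classes of the standard spheres. Attach $k$ trivial 2-handles to $I\times Y$, with belt spheres the first factors of the summands. Then attach 3-handles along the second factors of the splitting for $Y'$. The intersection matrix is the identity, so we obtain an s-cobordism rel boundary from $Y$ to $Y'$. Since $\Gamma$ is good, we may identify $Y$ with $Y'$.

{\em Step 2: The handlebody.} The matrix in (b) is unimodular, so $H_2(G_0[r])\to H_2(G_0[r],(G_0)_r)$ is onto with $\Z[\pi_1(G_0)]$ coefficients. Hence $H_1((G_0)_r)=0$ with these coefficients. That is, the kernel of $\pi_1((G_0)_r)\to\pi_1(G_0[r])=\pi_1(G_0)$ is perfect. It is normally generated by $r^*$, and so by $L_0=L$. Repeated use of Lemma~\ref{finger} gives links $L_n$ and decompositions
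$$\Sigma[L_n]=W_n\cup\Sigma[L_{n+1}],$$
where $\Sigma=G_r$, first for $G=G_0$ and then for $G=G_1,G_2,M$ by extension. In the last three cases, put $B_n=\Sigma[L_n]\cup H$. This is a cobordism from $S_n=\Sigma_{L_n}$ to $G$. Van Kampen's theorem and Lemma~\ref{finger}(b) give the following.
\begin{itemize}
\item[(1)] The inclusion $G\to B_n$ is a $\pi_1$-isomorphism, and $\Sigma[L_n]\to B_n$ is a homotopy equivalence.
\item[(2)] For $m\ge n$, there is a homotopy equivalence $\Sigma[L_n]\vee\bigvee S^1\to W_n\cup\cdots\cup W_m$. Its restriction $\iota$ to $\Sigma[L_n]$ fixes $S_n\cup W_n\cup\cdots\cup W_{m-1}$.
\end{itemize}
Over $M$, let $X_n=Y-B_n$. Then $X=X_0\le X_1\le\cdots$. The union $X_\infty$ has an exhausting Morse function with indices at most 2, so it is the interior of a possibly infinite 2-handlebody \cite[Appendix]{yfest}. We will show that $X_\infty\approx\inter Y$.

{\em Step 3: Engulfing.} We claim that over $M$, there is a homeomorphism of $B_n$, fixing $S_n$, that carries $B_{n+4}$ into any given neighborhood of $M$. To simplify notation, take $n=0$.

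First work over $G_1$, with coefficients in $\Z[\pi_1(G_1)]$. By (1), $H_*(B_1,S_1)$ is free on the cores $\delta_i$ of the 2-handles attached to $S_1$. By duality, $H_*(B_1,G_1)$ is concentrated in degree 2, where it is free on dual classes $\alpha_i\in\pi_2(B_1)$. By Lemma~\ref{finger}(b), $H_2(W_0,S_0)\to H_2(B_0,S_0)$ is onto. Therefore
$$H_2(B_0,S_0)\to H_2(B_0,W_0)=H_2(B_1,S_1)$$
is zero. It follows that the $\alpha_i$ vanish in $H_2(B_1,S_1)$, so their intersection matrix is zero.

In $\overline{B_1}\cup_{S_1}W_1$, consider the classes $\alpha_i$ in $\overline{B_1}$ and the dual spheres $\beta_i=\overline{\delta_i}\cup\iota(\delta_i)$. In the double $\overline{B_1}\cup B_1$, the sphere $\beta_i$ is homotopic to the double of $\delta_i$, so its integer self-intersection is zero. We can therefore add combinations of the $\alpha_j$ to the $\beta_i$ to make the intersection matrix of all these classes hyperbolic.

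Let $R=W_1\cup W_2$. By (2), the inclusion of $\overline{B_1}\cup W_1$ over $G_1$ into $\overline{B_1}\cup R$ over $G_2$ factors on fundamental groups through $\pi_1(G_1)\to\pi_1(G_2)$. So Theorem~\ref{local}(a) gives a splitting over $G_2$,
$$\overline{B_1}\cup R\approx A\#l(S^2\times S^2),$$
with standard spheres $\alpha_i,\beta_i$. Surgery on either family yields $A$, a cobordism from $G_2$ to $S_3$.

We now construct two s-cobordisms over $G_2$. First, regard $I\times B_1$ as a cobordism rel boundary from $I\times G_2$ to
$$\overline{B_1}\cup B_1=(\overline{B_1}\cup R)\cup B_3.$$
Its relative homology is free on the $\alpha_i$. Attaching 3-handles along these gives an h-cobordism from $I\times G_2$ to $A\cup B_3$.

Second, glue $I\times R$ to $I\times B_0$ by identifying $I\times S_1\subset I\times R$ with a bicollar of $S_1$ in $\{0\}\times B_0$. The result is a cobordism rel boundary from $W_0\cup R$ to $B_0\cup_{G_2}\overline{B_1}\cup R$. Up to homotopy, it is obtained from $W_0\cup R$ by attaching the disks $\delta_i$. Their boundaries are nullhomotopic in $R$. Using (1) and (2), we see that the cobordism and both of its ends have fundamental group $\pi_1(R)$. The class $\beta_i$ maps to $\pm\delta_i$ in relative homology, since the $\alpha_j$ map to zero. Attaching 3-handles along the $\beta_i$ thus gives an h-cobordism from $W_0\cup R$ to $B_0\cup A$.

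Both h-cobordisms have free fundamental groups, so they are s-cobordisms. The inclusion $I\times G_2\subset I\times M$ has cyclic image. By (2), so does the inclusion of $W_0\cup R$ over $G_2$ into $W_0\cup R\cup W_3$ over $M$. Two applications of Theorem~\ref{local}(b) now give homeomorphisms over $M$,
$$B_0=(W_0\cup R\cup W_3)\cup B_4\approx B_0\cup(A\cup W_3\cup B_4)\approx B_0\cup(I\times M).$$
The composite fixes $S_0$ and sends $B_4$ into $I\times M$. Identifying the last manifold with $B_0$ so that $I\times M$ becomes a thin collar proves the claim.

{\em Step 4: The limit.} Define homeomorphisms $f_j$ of $Y$ inductively, with $f_0$ the identity. Let $f_{j+1}=f_j\circ h_j$, where $h_j$ is supported in $B_{4j}$ and is chosen by Step 3 so that $f_{j+1}(B_{4j+4})$ lies within $1/(j+1)$ of $M$. Since $f_{j+1}=f_j$ on $X_{4j}$, these maps define an open embedding $X_\infty\to\inter Y$. Its image contains the complement of every $f_j(B_{4j})$, so it is onto. The remaining assertions follow from the theorems of Gompf quoted in the introduction.
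\end{proof}

\section{Kernels and localization at the boundary}\label{Kernels}

We now derive Theorem~\ref{model} from a statement about subhandlebodies, and prove the corollaries.

\subsection{Lifting intersection matrices}

\begin{lem}\label{lift}
Let $r\cup s$ be a framed link in a closed, connected 3-manifold $S$. Let $G\subset S$ be the exterior of a possibly empty graph $\Theta$ disjoint from the link. Suppose that the cores of the handles on $r$, together with nullhomotopies of $r$ in $S[s]$, form spheres in $S[r\cup s]$ with integral intersection matrix $\lambda$. After isotoping $r$ and sliding it over $s$, the same classes are formed by the cores and nullhomotopies in $G$, and these spheres have intersection matrix $\lambda$ in $G[r]$.
\end{lem}

\begin{proof}
Make each nullhomotopy transverse to $\Theta$ and to the cocores of the handles on $s$. It restricts to a planar surface mapping into $G$, whose inner boundaries are longitudes of $s$ and meridians of $\Theta$. Join these to the outer boundary by disjoint arcs, which we may assume to be embedded in $G$. Band sum $r$ with the inner boundaries along the arcs. This slides $r$ over $s$ and through $\Theta$, and the rest of the surface is the required nullhomotopy in $G$.

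The kernel $J$ of $\pi_1(G)\to\pi_1(S[r\cup s])$ is normally generated by $s$ and the meridians of $\Theta$. The new intersection numbers and reduced self-intersection numbers differ from the desired ones by sums of terms $\pm(g-gh)$ with $g\in\pi_1(G)$ and $h\in J$. To remove such a term, bring the relevant strands together along a path representing $g$. Begin the nullhomotopy by changing a crossing there and then changing it back. This exhibits $r$ as another link with a clasp, of either chosen sign, along a short arc. Slide that arc over $s$ and through $\Theta$, so that the group element of its double point becomes $gh$. This is an isotopy of $r$ in $S_s$. It changes the spheres by a homotopy in $S[r\cup s]$, and does not affect the other double points. Finally, the constant terms on the diagonal are correct because the integer intersection numbers have not changed.
\end{proof}

\begin{de}
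A {\em kernel} is a 2-handlebody $N=O\cup a$, where $O$ is a 2-handlebody homotopy equivalent to a graph, and $a$ is a set of 2-handles attached along nullhomotopic circles in $O$. We require the resulting spheres, called the {\em basis} of $N$, to have an integral, unimodular intersection matrix. The kernel is {\em plain} if $O$ has no 2-handles.
\end{de}

\noindent We often use the same symbol for 2-handles and their attaching link. Lemma~\ref{lift}, applied in the boundary of the union of the 0- and 1-handles, shows that every kernel $N$ contains a plain kernel $N'\le N$ with the same basis.

\begin{prop}\label{exist}
If $Y$ is simple homotopy equivalent to a finite 2-complex $K$, then $Y\#Z_0$ is homeomorphic to a 2-handlebody $Z$, where $Z_0$ is a sum of copies of $S^2\times S^2$ and at most one $E_8$-manifold. Moreover, there is a plain kernel $N\le Z$ whose basis is a basis of $H_2(Z_0)$.
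\end{prop}

\begin{proof}
By duality, $H_i(Y,M;\Z\Gamma)=0$ for $i\le1$. So $M$ is nonempty and connected, and $\pi_1(M)\to\Gamma$ is onto. After summing with the $E_8$-manifold if necessary, the Kirby--Siebenmann invariant vanishes. After summing with copies of $S^2\times S^2$, the manifold is smoothable \cite[Section~8.6]{FQ}. Choose a handle decomposition with one 0-handle and no 4-handles, and view the 3-handles as 1-handles attached to $M$. By sliding their feet around $M$, we can make them boundary summands $S^1\times B^3$ with nullhomotopic core circles. Suitably framed surgery on these circles turns them into 2-handles and adds copies of $S^2\times S^2$. This gives $Z$.

There is a simple homotopy equivalence $K'=K\vee\bigvee S^2\to Z$ sending the spheres to a basis $\alpha$ of $H_2(Z_0)$. After expanding $K$ and adding canceling 1- and 2-handles to $Z$, we can assume that it identifies the 1-skeleta. Let $e$ be the basis of $C_2(Z;\Z\Gamma)$ given by the handles. The 2-cells of $K'$ map to a basis $Fe$. After enlarging $Z_0$, the matrix $F$ is a product of elementary matrices and diagonal matrices with entries in $\pm\Gamma$.

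Enlarge $Z_0$ again, to obtain new nullhomotopic 2-handles $z$, one for each element of $e$. Slide them over $e$ so that their attaching words are the relators of $K'$ and their classes are $z+Fe$. Slide the handles $e$ over these to obtain $-F^{-1}z$, and then over each other to obtain $z$. Use them to change the handles $z_i+\alpha_i$ that correspond to the spheres of $K'$ into $\alpha_i$. Now the handles corresponding to the cells of $K$ present $\Gamma$, and the other 2-handles represent a basis of $H_2(Z_0)$. Apply Lemma~\ref{lift} with the former as $s$ and the latter as $r$.
\end{proof}

We can shrink any kernel $N$ as follows. By unimodularity, $H_1(\partial N;\Z[\pi_1(N)])=0$, so the kernel of $\pi_1(\partial N)\to\pi_1(N)$ is perfect. It is normally generated by the belt link $L_0$ of the 2-handles. Let $N^0$ be the union of the 0- and 1-handles. Apply Lemma~\ref{finger} repeatedly to $N-N^0=\partial N[L_0]$, and put $N^{j+1}=N^j\cup W_j$. Then $N^0\le N^1\le\cdots\le N$, with these properties:
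\begin{itemize}
\item[(3)] The complement $N-N^j$ consists of 2-handles attached along $L_j^*$, and $\pi_1(N-N^j)\to\pi_1(N)$ is an isomorphism.
\item[(4)] For $j\ge1$, there is a homotopy equivalence $N\vee\bigvee S^1\to N^j$ that fixes $N^{j-1}$ and sends the circles to $L_j^*$. For $j\ge2$, $N^j$ is a kernel with the same basis as $N$.
\end{itemize}
For the last assertion, note that the basis is represented in $N^1$. The inclusion $N^1\to N^j$ factors through $N$, so the intersection matrix in $N^j$ is integral.

\subsection{Proof of Theorem~\ref{model}}

We use the following result, proved in Section~\ref{Null}.

\begin{thm}\label{chain}
For $Y$ as in Theorem~\ref{main}, the 2-handlebody $Z\approx Y\#Z_0$ of Proposition~\ref{exist} can be chosen to contain kernels $N_0\le N_1\le N_2\le Z$ such that each inclusion has cyclic image, and the basis of $N_0$ is a basis of $H_2(Z_0)$.
\end{thm}

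\begin{proof}[Proof of Theorem~\ref{model}]
We may assume that $N_0$ is plain. We first find 2-handlebodies $Q_0\le Q_1\le Q_2\le Q_3=Z$ such that each inclusion $\partial Q_j\subset Q_{j+1}-Q_j$ has cyclic image. Let $Q_0=N_0^2$ and $N_3=Z$. Suppose inductively that $Q_j\le N_j$, with $\pi_1(N_j-Q_j)\cong\pi_1(N_j)$. By van Kampen's theorem, $\pi_1(N_{j+1}-Q_j)\cong\pi_1(N_{j+1})$. So $\partial Q_j$ has cyclic image in $N_{j+1}-Q_j$, and if $j=2$ we are done. Otherwise, the belt link $L$ of this cobordism normally generates the perfect kernel of $\pi_1(\partial N_{j+1})\to\pi_1(N_{j+1})$. Apply Lemma~\ref{finger}, and let $Q_{j+1}=N_{j+1}-\partial N_{j+1}[L']$. The map $\iota$ shows that the image of $\partial Q_j$ is still cyclic.

Next we construct the links. The handlebody $Q_0$ consists of a 1-handlebody $O$, the 2-handles $a$ of $N_0^1$, and the 2-handles of $W_1$. The handles $a$ are nullhomotopic in $O$. Let $r$ and $s$ be the belt links of these two sets of 2-handles in $S=\partial Q_0$. As a link in $\partial N_0^1$, $r$ is nullhomotopic in $N_0$. By (3) it is nullhomotopic in $N_0-N_0^1$, hence in $W_1$ by means of $\iota$, and hence in $S[s]$.

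Consider the basis of $H_2(Z_0)$ dual to the basis of $Q_0$. By general position, it is represented in $Q_0-O=S[r\cup s]$, with integral intersection matrix. Its intersection numbers with the cores of $a$ form the identity matrix. Since those cores are the cocores of the handles on $r$, each class is formed by one core of $S[r]$ and a nullhomotopy in $S[s]$. Apply Lemma~\ref{lift}, taking $G=G_0$ to be one side of a Heegaard splitting of $S$.

Now $Q_0=C\cup S[r]$, where $C$ is a 2-handlebody with belt link $s\subset S_r$. Sliding $r$ over $s$ is dual to sliding the other handles over $a$, so it does not change the attaching link $a\subset\partial O$. Hence $r^*$ is nullhomotopic in $C$. In $(G_0)_r$, it therefore lies in the normal closure of $s$ and the meridians of $\Theta$. Add canceling 1- and 2-handles to $C$. Slide the new belt circles over $s$ and through $\Theta$ until they form a link $L$ homotopic to $r^*$ in $(G_0)_r$. We obtain
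$$Q_0=X'\cup S_r[L]\cup S[r]$$
with $X'$ a 2-handlebody, and (b) and (c) hold.

It remains to transport $G_0$ to $M$. For $j=1,2,3$, let $G_j\subset\partial Q_j$ be a Heegaard handlebody, the exterior of a graph $\Theta_j$. Starting with $j=0$, attach the 1-handles of $Q_{j+1}-Q_j$ away from $G_j$, and let $S'$ be the resulting level. In $S'$, isotope $G_j$ to a thin neighborhood of a wedge of circles missing the attaching link of the 2-handles. We can then regard it as lying in $G_{j+1}$.

The map $\pi_1(G_{j+1})\to\pi_1(Q_{j+1}-Q_j)$ is onto. Its kernel is normally generated by the belt circles and the meridians of $\Theta_{j+1}$. Choose $x\in\pi_1(G_{j+1})$ mapping to a generator of the cyclic image of $\pi_1(G_j)$. By band summing with belt circles and meridians, we make each circle of the wedge homotopic in $G_{j+1}$ to a power of $x$. These moves are isotopies in $S'$. Apply the inverse of the resulting ambient isotopy to the attaching link. Then the handles of $Q_{j+1}-Q_j$ all miss the original $G_j$, which lies in $G_{j+1}$ with cyclic image.

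After doing this for $j=0,1,2$, we have (a), and every handle of $Z-Q_0$ is attached away from $G_0$. Since $S_r[L]\cup S[r]$ is a product away from $G_0$, these handles can be attached directly to $X'$. The result is $X$.
\end{proof}

\subsection{Cyclic fundamental groups}

\begin{proof}[Proof of Corollary~\ref{cyclic}]
By \cite{AF}, (a) implies (b), and by duality, (b) implies (c). Assume (c). The first paragraph of the proof of Proposition~\ref{exist} gives a 2-handlebody $Z\approx Y\#Z_0$. Arrange for one 1-handle to generate $\Gamma$ and for the others to be nullhomotopic, and remove the others by surgery as before.

The basis $\alpha$ of $H_2(Z_0)$ spans a free summand of $C_2(Z;\Z\Gamma)$, split off by intersecting with the dual basis. Its complement is stably free. For cyclic $\Gamma$, finitely generated stably free $\Z\Gamma$-modules are free \cite{B}, \cite{Sw}, and $SK_1(\Z\Gamma)=0$ \cite{BHS}, \cite{O}. So $\alpha$ extends to a basis, and we can assume that the change of basis has determinant in $\pm\Gamma$. (If the complement is nonzero, rescale one of its generators. Otherwise $\Gamma=\Z$, and all units have this form.) After further stabilization, this change of basis is realized by handle slides.

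The handles representing $\alpha$ now run algebraically zero times over the 1-handle, so they are nullhomotopically attached. Attaching 3-cells to $Z$ along $\alpha$ gives a complex that is simple homotopy equivalent both to $Y$ and to the union of the remaining handles. Thus Theorem~\ref{main} applies.
\end{proof}

\begin{Remark}
In this proof, Lemma~\ref{lift} yields a plain kernel with fundamental group $\Z$, which can serve as all three kernels in Theorem~\ref{chain}. Thus Corollaries~\ref{cyclic} and~\ref{examples} are independent of Section~\ref{Null}.
\end{Remark}

\begin{proof}[Proof of Corollary~\ref{examples}]
Every homology sphere bounds a compact, contractible manifold, and the double of any such manifold $Y$ is homeomorphic to $S^4$ \cite{F}. So $Y$ embeds in $\C^2$. Apply Corollary~\ref{cyclic} and \cite[Corollary~1.2]{steintop}, with $\inter Y$ as the ambient complex surface. Part (b) follows in the same way, using a flat disk in $B^4$ whose exterior is a homotopy circle \cite[Section~11.7]{FQ}. In (c), $F$ has a normal bundle \cite[Section~9.3]{FQ}. The fundamental group of its exterior is generated by a meridian, so Corollary~\ref{cyclic}(c) holds.
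\end{proof}

\section{Reducing the fundamental group of a kernel}\label{Null}

We now prove Theorem~\ref{chain}. The usual manipulations of immersed spheres give no control over the handles of their complements, so we work with attaching links instead.

\subsection{Fusions}

A framed link $\ell$ is a {\em fusion} of a framed link $\Lambda$ if it is obtained from $\Lambda$ by attaching disjoint bands, compatible with the framings, each of which reduces the number of components. The components of $\Lambda$ are its {\em pieces}. A fusion of a fusion is a fusion, by general position.

We use the following setting. The manifold $O$ is obtained from a 2-handlebody $O_0$ by attaching 1-handles. The link $\ell\subset\partial O$ is a fusion of a {\em central} link $\Lambda_0\subset\partial O_0$ and {\em local} links $\Lambda_j$, lying in disjoint 3-balls that miss $\Lambda_0$. Each component of $\ell$ has exactly one central piece.

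To define the {\em standard form} $(O',\ell')$, put each local link in the boundary of its own 4-ball. Join each local piece to the central piece of its component by a 1-handle, and fuse along bands running over these 1-handles.

\begin{lem}\label{standard}
\begin{itemize}
\item[a)] The pair $(O,\ell)$ is obtained from its standard form by attaching 1- and 2-handles away from the link. In particular, $O'\cup\ell'\le O\cup\ell$.
\item[b)] Suppose that some pieces in the boundary of a 4-ball form an unlink. Replace the ball by the disjoint union of thin neighborhoods of their standard disks and the exterior of thicker neighborhoods. The ball is recovered by attaching a 1-handle and a 2-handle for each disk, away from the link.
\end{itemize}
In both cases, the new handle decomposition arises by adding canceling pairs and sliding.
\end{lem}

\begin{proof}
Add a canceling 0- and 1-handle for each local link. For each band, add a 1-handle joining its ends and a canceling 2-handle running along it. Slide the band over the 2-handle, so that it runs over the 1-handle. The link now misses all other 1- and 2-handles attached to $O_0$. Sliding the feet of the 1-handles along the link makes each band end on a central piece. This proves (a).

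In (b), each gap is a copy of $I\times S^1\times D^2$ attached along $\partial I\times S^1\times D^2$. It consists of a 1-handle and a 2-handle. The latter is attached along the band sum, over the 1-handle, of the two copies of the meridian of the disk.
\end{proof}

\noindent We refer to (b) as {\em splitting off} the given pieces.

Suppose that $\phi\co\pi_1(O)\to\Gamma$ is trivial on $\pi_1(O_0)$, and fix a lift $\widetilde O_0$ of $O_0$ to the $\Gamma$-cover. Label a lift of a component of $\ell$ by $g$ if its central piece lies in $g\widetilde O_0$. This assigns {\em labels} to the pieces of each local link, well defined up to simultaneous left translation. If the labels within each local link agree, then $\phi$ is trivial on the standard form. The same holds after splitting off pieces, provided that the labels of the remaining pieces in each ball agree.

\subsection{Tree links}

To a unitrivalent tree $T$ is associated a 0-framed link $\Lambda_T\subset S^3$, with one component $K_x$ for each leaf $x$. An edge gives the Hopf link, and replacing a leaf by a pair of leaves Bing doubles its component. Thus a tripod gives the Borromean rings. We use two standard properties (cf.\ \cite{Co}).

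First, every proper sublink of $\Lambda_T$ is an unlink. Second, by the symmetry of the Borromean rings, for any leaf $x$ we have $\Lambda_T=K_x\cup\cP(m)$. Here $m$ is a meridian of $K_x$, and $\cP$ is the iterated Bing pattern given by $T$ rooted at $x$. If any one component of $\cP$ is deleted, the rest lies in a ball in the solid torus.

\begin{lem}\label{additive}
\begin{itemize}
\item[a)] Let $\cP$ be a pattern obtained by iterating Bing doubling and the formation of parallel copies. Applying $\cP$ to one component of a fusion gives a fusion of the link obtained by applying $\cP$ to each piece of that component.
\item[b)] A link obtained from $\Lambda_T$ by replacing components with parallel copies is a fusion of a split union of copies of $\Lambda_T$. There is one copy for each way of choosing a parallel of every component.
\item[c)] If $T$ has at least three leaves and $T'$ is obtained by pruning a leaf $z$, then $\Lambda_T$ is a fusion of the split union of the unknot $K_z$ and two copies of $\Lambda_{T'}$.
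\end{itemize}
\end{lem}

\begin{proof}
For parallel copies, (a) is clear. Draw the Bing double in a thickened annulus as a horizontal 2-braid $\tau^2\bullet\tau^{-2}$. Here $\tau$ is the braid generator, $\bullet$ is the hole of the annulus, lying between the strands, and the strands are closed up above and below. A neighborhood of two pieces and a band is a thickened disk with two holes. In it, the Bing double of the band sum is
$$\tau^2\bullet\bullet\,\tau^{-2}=(\tau^2\bullet\tau^{-2})(\tau^2\bullet\tau^{-2}).$$
The closure of this product is a fusion of the closures of its factors. Iterating proves (a).

For (b), double $K_x$. Then $m$ is a fusion of meridians of the two copies, so (a) applies. Repeat for the other parallels. For (c), the factorization $(\tau^2)(\bullet\,\tau^{-2})$ treats the Borromean rings, with $K_z$ passing through the hole. The general case follows by applying (a) to the other two components.
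\end{proof}

\begin{lem}\label{delta}
Let $\ell$ be a nullhomotopic framed link in a 3-manifold $S$, giving spheres in $S[\ell]$ with hyperbolic intersection matrix. Then $\ell$ is a fusion, compatible with the base paths, of a central split union of 0-framed Hopf links and some local Borromean rings.
\end{lem}

\begin{proof}
The nullhomotopy exhibits $\ell$ as the central link with clasps along disjoint arcs. After adding trivial kinks, the hypothesis says that the clasps occur in pairs with opposite signs and equal group elements. Passing an arc through a strand or an arc, exchanging two feet, and giving a clasp band a full twist are all realized by delta moves \cite[Section~4]{H}. Using these moves, we make the two clasps in each pair parallel and cancel them. A delta move is a fusion with local Borromean rings. It preserves the intersection matrix, which determines the framings.
\end{proof}

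From now until the end of Section~\ref{count}, all local links are unknots or tree links with at least three components. We say that a leaf lies {\em on} the component of $\ell$ containing its piece. To {\em graft} a tree $T$ with a chosen leaf $x$ onto a leaf $z$ of another tree, join $x$ to $z$ and erase the resulting bivalent vertex.

\begin{lem}\label{graft}
Let $x$ and $y$ be distinct leaves of one of the trees $T$. Let $\sigma\subset\ell$ be a sublink on which neither lies, with central pieces $\sigma_0$. Let $m$ be a meridian of the central piece of the component on which $x$ lies. Suppose that after surgery on $\sigma_0\subset\partial O_0$, the curve $m$ bounds an embedded disk missing the rest of $\Lambda_0$.

Then by passing to standard form and sliding over $\sigma$, we can replace $T$ by unknots and new trees, keeping $\Lambda_0$ and the other local links. Each new tree is a copy of an old one with $T$ grafted onto one or more of its leaves. The classes of the handles in the chain complex of the universal cover are unchanged. If no leaf of $T$ lies on $\sigma$, the new trees inherit their labels, each copy of $T$ being translated so that the label of $x$ matches that of the leaf it replaces.
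\end{lem}

\begin{proof}
In the standard form, cancel the 0-handle of $T$ against the 1-handle of $x$. The link in $\partial O_0$ becomes $\Lambda_0\cup\cP(m)$, with $\cP(m)$ in a thin solid torus $V$. The given disk restricts to an embedded planar surface bounded by $m$ and parallel copies of components of $\sigma_0$. Band summing these curves along arcs in the surface gives a 0-framed unknot $m_0$, split from $\Lambda_0$. Let $\sigma'$ consist of the corresponding close parallel copies of components of $\sigma$.

Arrange that at the foot of each band, a meridian disk of $V$ meets $\cP(m)$ only in $K_y$. Slide all strands through these disks over $\sigma'$, along the bands. These are handle slides, since $y$ does not lie on $\sigma$. The strands through each disk cancel algebraically and $V$ lies in a ball, so the classes of the handles do not change.

We analyze the new link. Undo the bands of $\ell$. If $T$ has a leaf $z$ on $\sigma$, the new strands along $\sigma'$ enter $V$ and run parallel to $K_z$. Undo the bands that lead there as well. This leaves extra parallel copies of $K_z$ in $V$, enlarging $\cP$ to a pattern $\cP^+$, and changes $\sigma'$ to a link $\sigma''$ disjoint from $V$. The new link is thus a fusion of the old pieces outside $V$ and the satellite $\cP^+(m')$, where $m'$ is the band sum of $m$ with $\sigma''$.

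The curve $m'$ is a fusion of $m_0$ and parallels of pieces in the other local links. By Lemma~\ref{additive}(b), each of those links, together with its parallels, is a fusion of itself and of copies having at least one piece on $m'$. Apply $\cP^+$ to the pieces of $m'$, using Lemma~\ref{additive}(a), and remove any extra parallels using (b). This gives the stated trees.

If no leaf of $T$ lies on $\sigma$, then $\cP^+=\cP$. A piece of $\sigma$ labeled $g$ is parallel to a piece of the lift of $m'$ through $g\widetilde O_0$. That lift carries the copy of $T$ in which $x$ is labeled $g$.
\end{proof}

\subsection{Killing a homomorphism}\label{count}

\begin{lem}\label{collide}
Let $\Gamma$ be a finitely generated group of subexponential growth, with a left-invariant word metric, and let $C>0$. There is an $h$ with the following property. Suppose the vertices of a finite unitrivalent tree are labeled in $\Gamma$, adjacent labels are at distance at most $2C$, and no three leaves have the same label. Then every vertex is within $h$ edges of a leaf.
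\end{lem}

\begin{proof}
For each directed edge, take the shortest nonbacktracking path that begins with it and ends at a leaf. Let $s$ be the greatest length of these paths. An edge realizing $s$ begins $2^{s-1}$ nonbacktracking paths of length $s$. These extend to paths of length less than $2s$ ending at distinct leaves. So $2^{s-1}$ is at most twice the number of elements in a ball of radius $4Cs$ in $\Gamma$. This bounds $s$.
\end{proof}

We need to keep track of one more property of our inclusions. Suppose $X'\le X$, both with free fundamental groups. There is a presentation of $\pi_1(X)$ whose generators are a basis of $\pi_1(X')$ and the 1-handles of $X-X'$, and whose relators are the 2-handles of $X-X'$. We write $X'\prec X$ if this presentation is stably Andrews--Curtis equivalent to one without relators. This relation is transitive.

\begin{thm}\label{kill}
Let $N$ be a plain kernel with hyperbolic intersection matrix, and let $\phi$ be a homomorphism from $\pi_1(N)$ to a subexponentially amenable group $\Gamma$. Then there is a plain kernel $N'\prec N$, with the same basis, on which $\phi$ is trivial.
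\end{thm}

\begin{proof}
The groups $\pi_1(N)$ are free and finitely generated. So the class of groups for which the theorem holds is closed under subgroups, quotients and directed unions. Applying the theorem twice shows that it is closed under extensions. We may therefore assume that $\Gamma$ is finitely generated, with subexponential growth.

{\em Step 1: Separating the two halves of the basis.} Write the attaching link as $a\cup b$, with $a_i$ dual to $b_i$. By Lemma~\ref{delta}, it is a fusion of central Hopf links $a_i^0\cup b_i^0$ in $\partial B^4$ and local Borromean rings.

Every tree has two leaves $x,y$ that both lie on $a$ or both lie on $b$. Lemma~\ref{graft} applies to them, with $\sigma$ the component dual to that of $x$. The new trees have more leaves than the one they replace. Repeating, we can assume that every tree has at least five leaves. Three of these lie on the same half of the link. Prune the others by Lemma~\ref{additive}(c), and pass to standard form. Now every tree is a tripod lying entirely on $a$ or entirely on $b$.

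{\em Step 2: Finding auxiliary handles.} For each tripod on $a$, with pieces $K,K_+,K_-$, split off $K_+$ and $K_-$. Then $K$ lies in the boundary of a genus-2 1-handlebody, where it is the commutator of the meridians $t_+$ and $t_-$ of the removed disks. Let $O_0$ be the union of the central ball, all balls and 1-handlebodies containing pieces of $a$, the 1-handles joining them to the central ball, and the 2-handles $a$. Its fundamental group is generated by the curves $t_\pm$, so it maps trivially to $\pi_1(N)$.

The 2-handle of the gap around $K_\pm$ is attached along a fusion of $t_\pm$ and a meridian of some $a_j$. Move this meridian along $a_j$ to the central ball and slide it over $b_j$, so that it cancels the parallel of $b^0_j$. Call the resulting handles $c_\pm$. By Lemma~\ref{additive}(b), the link $\ell=b\cup c_+\cup c_-$ is a fusion of the central link
$$\Lambda_0=b^0\cup t_+\cup t_-\subset\partial O_0$$
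with local Borromean rings and unknots. We now work with this $O_0$ and $\ell$.

Surgery on the curves $t_-$ restores the disks bounded by the pieces $K_-$. Each $K\cup K_+$ is an unlink. So the surgered manifold is a sum of copies of $S^1\times S^2$, in which $b^0\cup t_+$ consists of the circle factors. Their meridians bound disks in the complement. Thus Lemma~\ref{graft} applies, with $\sigma=c_-$, to every leaf of every tree that has no leaf on $c_-$.

{\em Step 3: Producing equal labels.} Label the trivalent vertices of the tripods arbitrarily, and let $C$ bound the distances between adjacent labels. Grafting preserves the conditions that this distance is at most $C$ on edges ending at leaves, and at most $2C$ on the other edges. Choose $h$ by Lemma~\ref{collide}.

Mark a trivalent vertex in each tree. Define the {\em weight} of the tree to be the number of trivalent vertices within $h$ edges of the mark. This is less than $3\cdot2^h$. Call a tree {\em bad} if it has no leaf on $c_-$ and no three leaves with equal labels.

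Choose a bad tree $T$ of least weight. It has a leaf $x$ within $h$ edges of its mark. Apply Lemma~\ref{graft}, and mark each new tree using one of its grafted copies of $T$. In that copy, $x$ has been replaced by a trivalent vertex, so the new tree has greater weight than $T$. Since weights are bounded, after finitely many repetitions there are no bad trees.

{\em Step 4: The new kernel.} Pass to standard form and discard the handles $c_-$. Each local link is now an unlink or has three pieces with equal labels. Split off all but one piece in the first case, and all but those three in the second. Let $N''\le N$ be the resulting 2-handlebody, with 2-handles $a$, $b$ and $c_+$. Then $\phi$ is trivial on $N''$.

In its 1-handlebody, $c_+$ is homotopic to the free generators $t_+$, the link $b$ is nullhomotopic, and the components of $a$ are products of commutators $[t_+,t_-]$. So the 1-handlebody together with $c_+$ is homotopy equivalent to a graph, and $a\cup b$ is nullhomotopic in it.

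We compute the intersection matrix. Attaching handles to $O_0$ along $b^0\cup t_+$ would give the sum of a 1-handlebody with copies of $S^2\times S^2$, containing embedded hyperbolic pairs. The spheres in $N''$ are obtained from those by replacing each parallel copy of a core by an immersed disk. This disk is made from a parallel core of $b$ or $c_+$, the bands, and disks bounded by the local pieces in their balls or 1-handlebodies. Any two of three retained pieces form a 0-framed unlink with the pieces split off. So they bound disjoint framed embedded disks in their 1-handlebody. That handlebody is aspherical, so all intersection numbers of the local disks vanish. Thus $N''$ is a kernel with hyperbolic intersection matrix.

Its basis is that of $N$. For $b$, this follows from Lemma~\ref{graft}. The sphere for $a_i$ is obtained by surgery from a closed surface in $O_0$. That surface lifts to the universal cover of $N$, where it represents the original class, and surgery does not change this class. Lemma~\ref{lift}, applied by sliding $a\cup b$ over $c_+$, now gives a plain kernel $N'\le N''$.

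Finally, consider the presentation of $\pi_1(N)$ given by all 1-handles and all 2-handles other than $a$ and $b$. Through Step 2, it changes only by canceling pairs, by slides of its handles over each other, and by slides over the nullhomotopic link $b$. After that, $c_\pm$ remain homotopic to the generators $t_\pm$ of $\pi_1(O_0)$. So up to Andrews--Curtis moves we can compute the presentation by collapsing $O_0$ and omitting $\ell$, and then it again changes only by canceling pairs and slides. Hence $N'\prec N$.
\end{proof}

\subsection{Reimbedding}

For a kernel $N\le Z$, write $N\ll Z$ if some of the 2-handles of $Z-N$ are attached along curves that are freely homotopic, in the union of $N$ and the 1-handles, to the elements of a basis of $\pi_1(N)$. The next lemma holds for arbitrary $\pi_1(Z)$.

\begin{lem}\label{reimbed}
If $N\ll Z$, then there are kernels $N'\ll N''\le Z$, with the same basis as $N$, such that $N''$ has trivial image in $Z$.
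\end{lem}

\begin{proof}
Let $c$ be the given 2-handles. Replace $N$ by $N^2$, and add the handles along $L_2^*$ to $c$. By (3) and (4), we can slide the old handles over the new ones so that $c$ is homotopic, in the boundary of $N\cup(\text{1-handles})$, to a link $t\subset\partial N$ representing a basis of $F=\pi_1(N)$. A crossing change is a band sum with a meridian. So $c$ is a fusion of $t$ and meridians $u_1,\dots,u_q$ of $t$. We ignore framings, which play no role here.

Let $S$ be the exterior of $t$ in $\partial N$. The restriction $H^1(\partial N;\Z F)\to H^1(t;\Z F)$ is onto, since $t$ represents a basis. By duality, so is $H_2(\partial N;\Z F)\to H_2(\partial N,S;\Z F)$. Since $H_1(\partial N;\Z F)=0$, the kernel of $\pi_1(S)\to F$ is perfect. It is normally generated by the belt circles of $N$ and the meridians of $t$. The latter are the belt circles of canceling pairs. We can therefore construct the sequence $N^j$ by applying Lemma~\ref{finger} within $S$. Each $W_j$ is then a product over a tubular neighborhood of $t$, and the meridians of $t$ are nullhomotopic in the rest of $W_j$.

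By general position, the 1-handles and the fusion $c$ can be attached to $N^{q+3}$. We use labels for the homomorphism to $\pi_1(Z)$, which is trivial on $N$. For $j=q,q-1,\dots,1$, proceed as follows. Move $u_j$ just outside the tubular neighborhood of $t$, leaving $u_1,\dots,u_{j-1}$ inside. Slide it over the 2-handles of $W_{j+2}$ until it is nullhomotopic, away from that neighborhood, in the level of $W_{j+2}$ below them. Then discard those 2-handles. Now $u_j$ is a fusion of a local unknot and local Hopf links. Its bands lie in $N$, so the two labels in each Hopf link agree.

At the end, $c$ is attached to $N^3\cup(\text{1-handles})$ along a fusion of $t$ and local links with constant labels. Let $N''$ be the standard form, with the handles $c$ attached. It has trivial image in $Z$. It is a kernel, since it is obtained from $N^3$ by adding 1-handles and killing the free generators $t$. The handles $c$ and the 2-handles of $W_2$ show that $N'=N^2$ satisfies $N'\ll N''$.
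\end{proof}

\begin{proof}[Proof of Theorem~\ref{chain}]
Take $N\le Z$ from Proposition~\ref{exist}. If $Z_0$ has no $E_8$ summand, let $E=B^4$. Otherwise, add eight copies of $S^2\times S^2$ to $Z_0$, $Z$ and $N$. Describe them by an $E_8$-plumbing $E$, with the same signature as $Z_0$, together with 0-framed meridians of its 2-handles. In either case, the orthogonal complement of $H_2(E)$ in $H_2(Z_0)$ is hyperbolic. Slide the other 2-handles $r$ of $N$ so that they represent a hyperbolic basis of it.

Let $S$ be the boundary of the union of $E^2$ and the 1-handles of $N$, and let $s$ be the 2-handles of $E-E^2$. By (3), $\pi_1(S[s])=\pi_1(N)$, so $r$ is nullhomotopic in $S[s]$. The resulting spheres are orthogonal to $H_2(E)$ and agree with the chosen classes modulo its span, so they equal those classes. Lemmas~\ref{lift}, \ref{delta} and~\ref{standard} give a boundary sum $E^2\natural P\prec N$, where $P$ is a plain kernel with hyperbolic intersection matrix. Applying Theorem~\ref{kill} to $P$, we obtain a kernel $N'\prec N$ with trivial image in $Z$.

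In fact $N'\ll Z$. Since $N'\prec N$, we can add canceling pairs and slide so that the presentation of $\pi_1(N)$ has the form $\langle x,y\mid y_i=w_i(x)\rangle$, with a basis of $\pi_1(N')$ among the $y_i$. Slide the 2-handles of $Z-N$ to remove the letters $y_i$ from their words. For $y_i$ in that basis, $w_i(x)$ is a consequence of these words. So further slides change the relator $y_iw_i^{-1}$ to $y_i$.

Lemma~\ref{reimbed} now gives $N''\ll N_2\le Z$, with $N_2$ having trivial image in $Z$. Applied to $N''\ll N_2$, it gives $N_0\ll N_1\le N_2$, with $N_1$ having trivial image in $N_2$. These are the required kernels.
\end{proof}

Our construction produces Stein open subsets, but does not control their closures. In particular, we do not decide whether $\Delta$ has a topologically pseudoconvex embedding in the sense of \cite{TPC}. The hypothesis on $\pi_1(Y)$ enters twice, in Step 1 of the proof of Theorem~\ref{main} and in Theorem~\ref{kill}.

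\begin{ques}
Is there a compact 4-manifold with the homotopy type of a wedge of circles whose interior is orientable but not homeomorphic to a Stein surface?
\end{ques}

\end{document}
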